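\documentclass[12pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\head}[1]{\medskip\textbf{#1}}

\begin{document}

\title{The Classification of Isoparametric Submanifolds of Higher Rank
in Hilbert Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
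We prove the conjecture that every full irreducible isoparametric
submanifold of rank at least $2$ in an infinite dimensional Hilbert space is
a principal orbit of the isotropy representation of an affine Kac--Moody
symmetric space. With Thorbergsson's theorem this determines, in every
dimension, all irreducible isoparametric submanifolds whose Dynkin diagram
has at least three nodes, and hence their marked Dynkin diagrams.

\begin{description}
\item \textsl{2020 Mathematics Subject Classification:} 53C42 (17B67; 53C35;
58B25)

\item \textsl{Key words and phrases:} Isoparametric submanifolds; Marked
Dynkin diagrams; Affine Kac--Moody algebras; Hermann actions.
\end{description}
\end{abstract}

\section{Introduction}

Our terminology is that of Hsiang, Palais and Terng [HPT] and of Terng [T1].
Isoparametric submanifolds are complete and connected, and Hilbert spaces are
real and separable.

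Answering a question in [HPT], Duan [Du] showed that the diagram $D_4$ with
uniform multiplicity $4$ is not the marked Dynkin diagram of an isoparametric
submanifold. We consider the general problem of finding all diagrams that
occur, finite or affine, and all submanifolds that belong to them.

Let $G$ be a compact, simply connected, simple Lie group with Lie algebra
$\fu$. We call $H\subset G\times G$ a \textsl{Hermann subgroup} if it is the
graph of an automorphism of $G$, or the product $G^{\rho_0}\times G^{\rho_1}$
of the fixed point groups of two involutions. The group
\[
P(G,H)=\{g\in H^1([0,1],G)\mid (g(0),g(1))\in H\}
\]
acts properly and isometrically on $L^2([0,1],\fu)$ by
$g\cdot w=gwg^{-1}-g'g^{-1}$, and its principal orbits are isoparametric
[T2]. These actions are the ones induced by the isotropy representations of
affine Kac--Moody symmetric spaces [HPTT], [HG].

\head{Theorem.} \textsl{Let $M$ be a full irreducible isoparametric
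submanifold of a Hilbert space $V$, whose Dynkin diagram has at least three
nodes.}

\textsl{(1) If $\dim V<\infty$, then $M$ is a principal orbit of the isotropy
representation of a symmetric space.}

\textsl{(2) If $\dim V=\infty$, there are a group $G$ as above, a Hermann
subgroup $H$, and a similarity of $L^2([0,1],\fu)$ onto $V$ that carries a
principal orbit of $P(G,H)$ onto $M$.}

\bigskip

Part (1) is Thorbergsson's theorem [Th]. It contains the result of [Du],
since a restricted root system of type $D_4$ has multiplicity $1$ or $2$. Our
contribution is part (2), in which the hypothesis says that the rank (the
codimension) of $M$ is at least $2$. The hypothesis is needed in both parts,
because there are inhomogeneous examples with two nodes [FKM], [TT].

Part (2) is the conjecture stated in the introduction of [GH1], which grew
out of [HPTT]. Heintze and Liu [HL2] proved that $M$ is homogeneous. Weinl
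[We] proved the conjecture under additional assumptions. Gorodski and Heintze
[GH1] showed that $M$ is determined by the second fundamental form and its
covariant derivative at one point, and attached an affine root system to $M$
(see also [GH2]). We depend on [HL2] and [GH1] through the statements (2-3),
(2-4) and (2-6) below.

\head{Corollary.} \textsl{(1) A connected marked Dynkin diagram with at least
three nodes belongs to an isoparametric submanifold if and only if it belongs
to a symmetric space or to an action of $P(G,H)$ with $H$ a Hermann
subgroup.}

\textsl{(2) A polar proper Fredholm action of a connected group on an
infinite dimensional Hilbert space, whose principal orbits are full,
irreducible and of codimension at least $2$, has the same orbits as such an
action of $P(G,H)$, up to a similarity.}

\bigskip

The affine diagrams in (1) are computed in [We]. Statement (2) is the
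analogue of Dadok's theorem [Da]. It follows from the Theorem because a
principal orbit of a polar action is isoparametric and the other orbits are
its parallel manifolds [T1].

In the proof we glue the simple Lie algebras of the rank two slices of $M$
into one graded Lie algebra (Section 3), show that it is a real form of a
loop algebra (Section 4), and identify $V$ with the completion of its
noncompact part (Section 5). In finite dimensions, a Lie algebra was built
from a polar representation by Eschenburg and Heintze [EH], by a different
method.

\section{Isoparametric submanifolds of affine type}

From now on $\dim V=\infty$, and $M\subset V$ is full, irreducible and
isoparametric of rank $r\geq 2$. We write $\langle\,,\rangle$ for the inner
product of $V$. Choose $x\in M$, let $\fa$ be the normal space at $x$, and let
$\cF$ be the set of focal hyperplanes in $\Sigma=x+\fa$. The first two facts
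are from [T1] and [HL1].

\medskip\noindent (2-1) $\cF$ is the set of reflection hyperplanes of an
irreducible affine Weyl group $W$ of rank $r$. The space $T_xM$ is the
Hilbert sum of a subspace $E_0$ and of finite dimensional subspaces $E_L$,
$L\in\cF$. If $A_v$ is the shape operator of $v\in\fa$, then $1-A_v$ is the
identity on $E_0$ and the scalar $f_L(x+v)$ on $E_L$, where $f_L$ is the
affine function on $\Sigma$ with $f_L|_L=0$ and $f_L(x)=1$.

\medskip

The chamber $\Omega$ containing $x$ is a simplex. Let $L_i$, $i\in S$, be its
$r+1\geq 3$ walls, and put $E_i=E_{L_i}$. Two distinct indices $i,j$ are
\textsl{adjacent}, and $\{i,j\}$ is an \textsl{edge}, if $L_i$ and $L_j$ are
not orthogonal. For $J\subset S$ with $|J|\leq 2$ the intersection
$L_J=\bigcap_{j\in J}L_j$ is nonempty; here $L_\emptyset=\Sigma$. Let
$\fa_J\subset\fa$ be the subspace orthogonal to $L_J$, and put
\[
V_J=\fa_J\oplus\bigoplus_{L\supset L_J}E_L .
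\]
We identify $x+V_J$ with $V_J$ by taking as origin the point where it meets
$L_J$.

\medskip\noindent (2-2) The parallel manifold through a generic point $p$ of
$L_J$ has normal space $\fa+V_J$ at $p$. The fiber of $M$ over $p$ is the
\textsl{slice} $M_J$, a compact full isoparametric submanifold of $x+V_J$ of
rank $|J|$. For a generic point of $L\in\cF$ the normal space is
$\fa\oplus E_L$, and the fiber is the curvature sphere $S_L(x)$.

\medskip\noindent (2-3) [HL2, Theorem B] The set $Q$ of points that can be
joined to $x$ by a finite chain of curvature spheres is dense in $M$.

\medskip\noindent (2-4) [HL2, Proposition 2.2] If $J$ is an edge, $M_J$ is a
principal orbit of the isotropy representation of an irreducible symmetric
space.

\medskip

Thus to each edge $J$ belongs a noncompact simple real Lie algebra with
Cartan decomposition $\fg_J=\fk_J\oplus V_J$, where
$\fk_J\subset\mathfrak{so}(V_J)$ and $\fa_J$ is maximal abelian in $V_J$. Let
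\[
\fk_J=\fm_J\oplus\bigoplus_{\beta>0}\fk_\beta,\qquad
V_J=\fa_J\oplus\bigoplus_{\beta>0}\fp_\beta
\]
be the restricted root decompositions, the positive roots being those
positive at $x$. Each $L\supset L_J$ corresponds to an indivisible root
$\beta>0$, and $E_L=\fp_\beta\oplus\fp_{2\beta}$. The two walls $L_j$,
$j\in J$, correspond to the simple roots. We recall that each $\fp_\beta$ is
an irreducible $\fm_J$-module [Ko], and that
$\dim\fp_{2\beta}<\dim\fp_\beta$ [He, Ch.~X].

\bigskip

Let $\cK$ be the Lie algebra of those Killing fields $y\mapsto By+b$ of $V$,
with $B$ bounded and skew, that are tangent to $M$. We regard them as linear
operators on $\widehat V=V\oplus\R$, with points in $V\times\{1\}$ and
vectors in $V\times\{0\}$. So $\xi y$ is the value of $\xi$ at a point $y$,
$\xi Y$ is the image of a vector $Y$ under the linear part, and the bracket
is the commutator. Let $\widehat\fa\subset\widehat V$ be the linear span of
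$\Sigma$, and let $\delta\in\widehat\fa^{\,*}$ be the function equal to $1$
on $\Sigma$. Its kernel is $\fa$.

The flow of $\xi\in\cK$ preserves $M$. It permutes the countably many
curvature normal fields continuously, so it fixes each of them. As they span
the normal bundle, the flow preserves every parallel normal field and every
parallel manifold. Hence
\begin{equation}
\xi(x+v)=(1-A_v)\,\xi x\in T_xM,\qquad v\in\fa . \tag{2-5}
\end{equation}
If a product $g$ of such flows preserves $\Sigma$, then it permutes $\cF$,
and $gE_L=E_{gL}$ by (2-2). If it fixes $x$, it fixes $\Sigma$ pointwise. Let
$\cK_J$ be the subalgebra of fields that vanish on $L_J$. By (2-2) its flows
preserve $x+V_J$ and $M_J$. By (2-5), $\cK_\emptyset$ consists of all fields
in $\cK$ that vanish at $x$.

We say that $\xi\in\cK$ is \textsl{canonical along} $L\in\cF$ if
$\xi x\in E_L$ and $\xi E_{L'}\perp E_{L'}$ for all $L'\in\cF$ not parallel
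to $L$. Such a field vanishes on $L$, by (2-5).

\medskip\noindent (2-6) [HL2, \S 4], [GH1] For all $L\in\cF$ and $X\in E_L$
there is a field $\xi\in\cK$, canonical along $L$, with $\xi x=X$.

\medskip

Indeed, the one-parameter groups of isometries constructed by Heintze and Liu
preserve $M$, move $x$ within $S_L(x)$, and move each other curvature sphere
$S_{L'}(x)$ along curves orthogonal to its curvature distribution. The
continuity theorem of Gorodski and Heintze says that their generators are
everywhere defined and bounded. In the notation of [GH1], $\Gamma_XY$ is the
tangential part of $\xi Y$.

\head{Lemma 1.} \textsl{(1) If $J$ is an edge, restriction to $V_J$ maps
$\cK_J$ onto $\fk_J$. If $L\supset L_J$ corresponds to $\beta$, a canonical
field along $L$ restricts to the element of $\fk_\beta\oplus\fk_{2\beta}$
that has the same value at $x$.}

\textsl{(2) If $i\neq j$ are not adjacent, a canonical field along $L_i$
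annihilates $V_{\{j\}}$.}

\textbf{Proof.} (1) The identity component of the group of orthogonal maps of
$V_J$ that preserve $M_J$ is irreducible and is not transitive on the unit
sphere. Its Lie algebra contains the values of the curvature tensor of
$\fg_J$. By Simons' theorem [Si] the group preserves this tensor. It
therefore acts by automorphisms of $\fg_J$, and its Lie algebra is $\fk_J$.
So $\cK_J$ restricts into $\fk_J$.

The root spaces of a system of simple roots and of their negatives generate
$\fg_J$. Consequently

\medskip\noindent (2-7) an element of $\fm_J$ that annihilates $E_{L'}$ for
both walls $L'$ of some Weyl chamber of $\fg_J$ is zero.

\medskip\noindent Let $\xi$ be canonical along $L$, and let
$k\in\fk_\beta\oplus\fk_{2\beta}$ have the same value at $x$. For
$L'\supset L_J$, $L'\ne L$, the bracket relations give
$kE_{L'}\perp E_{L'}$. The difference $\xi|_{V_J}-k$ lies in $\fm_J$, so it
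preserves $E_{L'}$, and hence annihilates it. At least three hyperplanes
contain $L_J$, so some chamber of $\fg_J$ does not have $L$ as a wall. By
(2-7), $\xi|_{V_J}=k$.

By (2-6) the image of $\cK_J$ now contains the subalgebra generated by all
$\fk_\beta$. This is an ideal of $\fk_J$. Its orthogonal complement is an
ideal that annihilates $\fa_J$, hence the irreducible module $V_J$. So the
complement is zero.

(2) For $J=\{i,j\}$ we have $V_J=V_{\{i\}}\oplus V_{\{j\}}$. The field
preserves $V_J$ and $V_{\{i\}}$, hence $V_{\{j\}}$. It annihilates
$\fa_{\{j\}}$, which is parallel to $L_i$. So it preserves $E_j$ and, being
canonical, annihilates it.$\square$

\bigskip

Let $K$ be the group generated by the flows of the canonical fields along the
walls $L_i$, $i\in S$.

\head{Lemma 2.} \textsl{(1) The orbit $Kx$ is dense in $M$.}

\textsl{(2) $\cK_\emptyset$ acts faithfully on $\bigoplus_{i\in S}E_i$.}

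\textsl{(3) For $X\in E_i$ there is only one canonical field $\xi_X$ along
$L_i$ with value $X$ at $x$. It is linear in $X$, and
$[z,\xi_X]=\xi_{zX}$ for $z\in\cK_\emptyset$. Moreover
$g\xi_Xg^{-1}=\xi_{gX}$ if $g$ is a product of flows of $\cK$ that fixes
$x$.}

\textbf{Proof.} (1) By (2-6), the group generated by the flows of the
canonical fields along $L_i$ has an open orbit in the sphere $S_{L_i}(x)$. So
it is transitive on this sphere and on the concentric ones. An element that
takes $x$ to its antipode fixes $L_i$ pointwise, hence acts on $\Sigma$ as the
reflection in $L_i$. Thus every element of $W$ is induced by an element of
$K$. Conjugating by these elements, we find $S_L(x)\subset Kx$ for all
$L\in\cF$. So $Kx$ contains every curvature sphere that it meets. Hence
$Q\subset Kx$, and (2-3) applies.

(2) Let $\mathcal Z$ be the kernel of the action. By (2-7), each
$z\in\mathcal Z$ vanishes on $x+V_J$ whenever $|J|=2$. The flow $g$ of a
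canonical field along $L_i$ preserves $x+V_{\{i,j\}}$ for all $j\ne i$. So
$gzg^{-1}$ vanishes on these spaces, and lies in $\mathcal Z$. Thus $K$
normalizes $\mathcal Z$, and $z$ vanishes on $Kx$. Since $M$ is full, (1)
gives $z=0$.

(3) By Lemma 1, the difference of two such fields annihilates every $E_j$,
including $E_i$ because $i$ lies on an edge. It is zero by (2). The other
assertions follow from uniqueness.$\square$

\head{Lemma 3.} \textsl{(1) If $i\ne j$ are not adjacent, then
$[\xi_X,\xi_Y]=0$ for $X\in E_i$ and $Y\in E_j$.}

\textsl{(2) If $J=\{i,j\}$ is an edge, $\cK_J$ has an ideal that restricts
isomorphically onto $\fk_J$ and contains $\xi_X$ for all $X\in E_i\cup E_j$.}

\textbf{Proof.} Put $J=\{i,j\}$ in both cases. By Lemma 2, $\cK_J$ has finite
dimension. With a point of $L_J$ as origin it consists of bounded skew
operators, and its inner automorphisms preserve the operator norm. So it is a
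compact Lie algebra.

(1) By Lemma 1, $z=[\xi_X,\xi_Y]$ annihilates $V_J$. So $z\in\cK_\emptyset$
and $[z,\xi_X]=\xi_{zX}=0$. Hence $e^{t\ad\xi_X}\xi_Y=\xi_Y+tz$. This is
bounded in $t$, so $z=0$.

(2) Let $\fz$ be the kernel of the restriction, and let
$s:\fk_J\to\cK_J$ be a splitting onto a complementary ideal. Write
\[
\xi_X=s(\xi_X|_{V_J})+\lambda(X),\qquad \lambda(X)\in\fz .
\]
For $z\in\fz$ we have $[z,\xi_X]=\xi_{zX}=0$, so $\lambda(X)$ is central in
$\cK_J$. Let $Z$ be the isotropy group of $x$ in the connected subgroup of
$SO(V_J)$ with Lie algebra $\fk_J$. Each element of $Z$ is induced by a
product of flows of $\cK_J$, and such a product fixes the center of $\cK_J$.
By Lemma 2, $\lambda$ is $Z$-invariant. So it vanishes on every
$\fp_\beta\subset E_i\oplus E_j$ in which $Z$ has no nonzero fixed vector.

Suppose that $Z$ fixes a nonzero vector in some $\fp_\beta$. Then
$\dim\fp_\beta=1$. By the list of simple Lie algebras of real rank two [He,
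Ch.~X], either $\fg_J$ is split, or $\fg_J$ is Hermitian and $\beta$ is
\textsl{long}, that is, of maximal length. In the split case $Z$ contains,
for each root $\gamma$, an element acting on $\fp_\beta$ by
$(-1)^{\beta(\gamma^\vee)}$. These signs are all $+1$ only for the long roots
of $\mathfrak{so}(2,3)$, which is Hermitian. So $\lambda=0$, and we are done,
unless $\fg_J$ is Hermitian.

In the Hermitian case the root system is $C_2$ or $BC_2$. Then
$E_i\oplus E_j$ contains exactly one long root space $\R X_0$, and $\lambda$
vanishes on its other root spaces. Let $\zeta$ span the center of $\fk_J$. It
acts invertibly on $V_J$, so $\zeta\notin\fm_J$. Being fixed by $Z$, it has
no component in $\fk_\beta$ unless $\beta$ is long. Since the long roots are
conjugate, its component in each long $\fk_\beta$ is nonzero. Thus the inner
product with a multiple of $\zeta$ is a character $\chi$ of $\fk_J$ that is
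$1$ on $\xi_{X_0}|_{V_J}$ and vanishes on the $\fk_\beta$ with $\beta$ not
long. The image of the splitting $k\mapsto s(k)+\chi(k)\lambda(X_0)$ is the
required ideal.$\square$

\head{Remark 1.} Lemmas 1 and 2 overlap with the study of the canonical
homogeneous structure in [GH1]. The spaces $U_i$ and the functions $\alpha_i$
of the next section also have counterparts there, in the construction of the
affine root system of $M$.$\square$

\section{The Lie algebra generated by the slices}

For each edge $J$ we identify $\fk_J$ with an ideal of $\cK_J$ as in Lemma 3.
Then $\fm_J$ is an ideal of $\cK_\emptyset$, and so is
\[
\fm=\sum_{J\text{ an edge}}\fm_J .
\]
It is a compact Lie algebra. We have $\fm=\fz_J\oplus\fm_J$, where $\fz_J$ is
the annihilator of $V_J$ in $\fm$. The direct sum $\fr_J=\fz_J\oplus\fg_J$ is
a reductive Lie algebra. Its Cartan involution $\theta$ has fixed algebra
$\fm+\fk_J\subset\cK$.

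Let $U_i$ be the irreducible $\fm$-submodule of largest dimension in $E_i$.
For every edge $J\ni i$ it is the space $\fp_\beta$ of the simple root
corresponding to $L_i$. The root space of $2\beta$ is spanned by brackets of
root vectors of $\beta$. So, by Lemma 2, $\fm$ acts faithfully on
$U=\bigoplus_i U_i$.

Choose $\alpha_i\in\widehat\fa^{\,*}$, zero on $L_i$ and positive on
$\Omega$, so that for each edge $J=\{i,j\}$ the restrictions of
$\alpha_i,\alpha_j$ to $\fa_J$ are the simple roots of $\fg_J$ up to a common
factor. This is possible because the diagram of $W$ is either a tree, or a
cycle with simple bonds; in the second case we give all $\alpha_i|_{\fa}$ the
same length. By rescaling the bracket $V_J\times V_J\to\fk_J$ we make each
common factor equal to $1$. Since $\Omega$ is a simplex, the $\alpha_i$ form
a basis of $\widehat\fa^{\,*}$, and
\begin{equation}
\delta=\sum_{i\in S}c_i\alpha_i\quad\text{with all }c_i>0. \tag{3-1}
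\end{equation}
Define $h_i\in\fa$ by $\langle h_i,v\rangle=\alpha_i(v)$ for $v\in\fa$, and
$d\in\widehat\fa$ by $\alpha_i(d)=1$ for all $i$.

For $X\in U_i$ put $\kappa_X=-\alpha_i(x)\xi_X$. By (2-5),
$\kappa_Xh=-\alpha_i(h)X$ for $h\in\widehat\fa$. For $X,Y\in U_i$ put
\[
\mu(X,Y)=\tfrac12\bigl([\kappa_X,\kappa_Y]-\xi_{X'}\bigr),
\qquad\text{where } X'=[\kappa_X,\kappa_Y]x\in E_i .
\]
The map $\mu$ is skew and $\fm$-equivariant, and no edge enters its
definition. By Lemma 1,

\medskip\noindent (3-2) $\mu(U_i,U_i)$ annihilates $U_j$ if $j\neq i$ is not
adjacent to $i$.

\head{Lemma 4.} \textsl{Let $J=\{i,j\}$ be an edge, and put
$X^\pm=\frac12(\kappa_X\pm X)\in\fg_J$ for $X\in U_i\cup U_j$. Then
$\mu(U_i,U_i)\subset\fm_J$, and for $X\in U_i$, $z\in\fm$, $h\in\fa_J$ we
have in $\fr_J$}
\begin{equation}
\begin{gathered}
{[z,X^\pm]}=(zX)^\pm,\qquad [h,X^\pm]=\pm\alpha_i(h)X^\pm,\\
[X^+,Y^-]=\begin{cases}
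\mu(X,Y)-\frac12\langle X,Y\rangle h_i, & Y\in U_i,\\
0, & Y\in U_j .
\end{cases}
\end{gathered}
\tag{3-3}
\end{equation}

\textbf{Proof.} Let $e$ be the root vector of $\alpha_i$ with
$e-\theta e=X$. Then $[e+\theta e,h]=-\alpha_i(h)X$, so
$e+\theta e=\kappa_X$ by Lemmas 1 and 3. Thus $X^+=e$ and $X^-=\theta e$.
This gives the first line, and also the case $Y\in U_j$ because
$\alpha_i-\alpha_j$ is not a root.

Let $Y\in U_i$. Then
\[
[\kappa_X,\kappa_Y]=(1+\theta)[X^+,Y^-]+(1+\theta)[X^+,Y^+].
\]
The first term lies in $\fm_J$. The second lies in $\fk_{2\alpha_i}$, so it
equals $\xi_{X'}$. Hence $\mu(X,Y)$ is the $\fm_J$-component of $[X^+,Y^-]$.
Let $B$ be the multiple of the Killing form of $\fg_J$ that equals
$\langle\,,\rangle$ on $V_J$. Then $\langle X,Y\rangle=-2B(X^+,Y^-)$ and
$B([X^+,Y^-],h)=\alpha_i(h)B(X^+,Y^-)$, which gives the
$\fa_J$-component.$\square$

\bigskip

We now use (3-3) as a definition. Let $\widehat\fg^{\,0}=\fm\oplus\widehat\fa$
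with $\widehat\fa$ central, and let $\fg^{\pm1}=\bigoplus_iU_i^\pm$ be two
copies of $U$. Define brackets by (3-3), for all $h\in\widehat\fa$ and all
$i\neq j$ in $S$. The pairing $\fg^1\times\fg^{-1}\to\widehat\fg^{\,0}$ is
$\widehat\fg^{\,0}$-equivariant. So
$\fg^{-1}\oplus\widehat\fg^{\,0}\oplus\fg^1$ is a \textsl{local Lie algebra}
in the sense of Kac. Among the $\mathbb Z$-graded Lie algebras generated by a
given local part there are a maximal and a minimal one [K1, Proposition 4].
Let
\[
\widehat\fg=\widehat\fg^{\,0}\oplus\bigoplus_{n\ne0}\fg^n
\]
be the minimal one. It has no nonzero graded ideal that meets the local part
trivially. Therefore

\medskip\noindent (3-4) if $u\in\fg^{\pm n}$, $n\geq2$, commutes with
$\fg^{\mp1}$, then $u=0$.

\medskip

The grading is the eigenspace decomposition of $\ad d$. The map that is $1$
on $\fm$ and $-1$ on $\widehat\fa$, and that interchanges $X^+$ and $X^-$, is
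an automorphism of the local part. It extends to an involution $\theta$ of
$\widehat\fg$. Let $\fg\subset\widehat\fg$ be the ideal of codimension one
obtained by replacing $\widehat\fa$ with $\fa$.

\head{Lemma 5.} \textsl{(1) For each edge $J$, the obvious map in degrees
$-1,0,1$ extends to an embedding $\fr_J\subset\fg$ that commutes with
$\theta$.}

\textsl{(2) If $i\neq j$ are not adjacent, $U_i^+\oplus U_i^-$ commutes with
$U_j^+\oplus U_j^-$.}

\textsl{(3) $\fg$ is generated by $\fg^1$ and $\fg^{-1}$, and $\fm\oplus\fa$
acts faithfully on $\fg^1$.}

\textbf{Proof.} (1) Grade $\fr_J$ by the height of restricted roots. By Lemma
4, the maximal graded Lie algebra with the local part of $\fr_J$ maps to
$\fg$. It also maps onto $\fr_J$, with a graded kernel $N$ that is zero in
degrees $-1,0,1$. Let $u$ be the image in $\fg$ of an element of $N^n$,
$n\ge2$. By induction on $n$, $u$ commutes with $U_k^-$ for $k\in J$. It
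commutes with $U_k^-$ for $k\notin J$ as well, since it lies in the
subalgebra generated by the $U_j^+$, $j\in J$. So $u=0$ by (3-4). Negative
degrees are treated in the same way. We obtain a homomorphism $\fr_J\to\fg$.
It is injective, because every nonzero ideal of $\fr_J$ meets degree zero.

(2) By (3-2), and since $\alpha_j(h_i)=0$, the space $[U_i^+,U_i^-]$ commutes
with $U_j^\pm$. The same holds with $i,j$ interchanged. So $[U_i^+,U_j^+]$
commutes with $\fg^{-1}$ and is zero by (3-4). Now apply $\theta$ and (3-3).

(3) The algebra $\fg_J$ is generated by its parts of degree $\pm1$, and the
spaces $\fm_J\oplus\fa_J$ span $\fm\oplus\fa$. On $\fg^1\cong U$ the algebra
$\fm$ acts faithfully by skew maps, and $\fa$ acts faithfully by symmetric
maps.$\square$

\bigskip

Write $\widehat\fg=\fk\oplus\widehat\fp$ and $\fg=\fk\oplus\fp$ for the
eigenspace decompositions of $\theta$. From now on a \textsl{root} is a
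nonzero weight $\alpha$ of $\widehat\fa$ in $\widehat\fg$. It is an integral
combination of the $\alpha_i$ with coefficients of one sign, and its weight
space $\fg_\alpha$ has finite dimension. With
$\fk_\alpha=(1+\theta)\fg_\alpha$ and $\fp_\alpha=(1-\theta)\fg_\alpha$,
which extends our earlier notation,
\[
\fk=\fm\oplus\bigoplus_{\alpha>0}\fk_\alpha,\qquad
\widehat\fp=\widehat\fa\oplus\bigoplus_{\alpha>0}\fp_\alpha .
\]
We extend $\delta$ to $\widehat\fp$ by zero on the $\fp_\alpha$. The root
spaces of the multiples of $\alpha_i$ are generated by $U_i^\pm$. Hence

\medskip\noindent (3-5) a root proportional to $\alpha_i$ is $\pm\alpha_i$ or
$\pm2\alpha_i$, and its root space lies in $\fg_J$ for every edge $J\ni i$.

\section{Computation with the Cartan matrix}

Let $\omega$ be the antilinear extension of $\theta$ to the complexification
$\fg_\C$. Choose a Cartan subalgebra $\ft$ of $\fm$ and a positive system for
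$\fm_\C$, with simple root vectors $e_a$, $a\in I_\fm$. For $i\in S$ let
$e_a$, $a\in I_i$, be lowest weight vectors of the irreducible summands of the
$\fm_\C$-module $(U_i^+)_\C$. Let $I$ be the disjoint union of $I_\fm$ and the
$I_i$, and let $\gamma_a$ be the weight of $e_a$ under
$(\ft\oplus\widehat\fa)_\C$.

Let $J=\{i,j\}$ be an edge. Then $\ft\oplus\fa_J$ is a Cartan subalgebra of
$\fr_J$, and $\omega$ is the conjugation of $(\fr_J)_\C$ with respect to a
compact form. The positive roots of $\fm_\C$, together with the roots of
positive degree, form a positive system of $(\fr_J)_\C$. Since the part of
positive degree is generated in degree one, the simple root vectors are
exactly the $e_a$ with $a\in I_\fm\cup I_i\cup I_j$. We can therefore scale
each $e_a$ so that
\[
e_a,\qquad f_a=-\omega e_a,\qquad \gamma_a^\vee=[e_a,f_a]
\]
form a standard $\mathfrak{sl}_2$-triple. Two such triples either belong to
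the Chevalley generators of one $(\fr_J)_\C$, or commute by Lemma 5. So
\[
C=\bigl(\gamma_b(\gamma_a^\vee)\bigr)_{a,b\in I}
\]
is a generalized Cartan matrix, and the $e_a,f_a,\gamma_a^\vee$ satisfy its
Chevalley and Serre relations. By Lemma 5 they generate $\fg_\C$.

We need the following facts about an indecomposable generalized Cartan matrix
$D$, its Kac--Moody algebra $\fg(D)$, and the derived algebra $\fg'(D)$ with
its center $\mathfrak c$.

\medskip\noindent (4-1) [K2, Ch.~4] If $Du=0$ for a nonzero vector $u\ge0$,
then $D$ is of affine type, and its kernel is spanned by a vector with
positive entries.

\medskip\noindent (4-2) [K2, Proposition 1.7, Theorem 9.11] An ideal of
$\fg(D)$ is central or contains $\fg'(D)$. If $D$ is affine, the Chevalley
and Serre relations present $\fg'(D)$, and the Serre relations present the
subalgebra generated by the $e_a$.

\medskip\noindent (4-3) [K2, Ch.~7 and 8] Let $D$ be affine. Grade $\fg'(D)$
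by $\deg e_a=-\deg f_a\in\{0,1\}$, these degrees being not all zero. Then
there are a simple complex Lie algebra $\fs$, a compact form $\fu$, and an
automorphism $\sigma$ of $\fu$ of finite order $m$ such that, with
$T=2\pi/m$, the algebra $\fg'(D)/\mathfrak c$ is isomorphic to the algebra of
trigonometric polynomials
\[
\cL(\fs,\sigma)=\Bigl\{u(t)=\sum u_ne^{\sqrt{-1}nt}\ \Big|\ u_n\in\fs,\
u(t+T)=\sigma u(t)\Bigr\}.
\]
The degree corresponds to $n$, and the antilinear involution
$e_a\mapsto-f_a$ corresponds to pointwise conjugation with respect to $\fu$.

\head{Lemma 6.} \textsl{Every indecomposable block $D$ of $C$ is affine, and
$\fg_\C$ is the direct sum of the corresponding algebras
$\fg'(D)/\mathfrak c$. Either there is one summand, or there are two and the
conjugation with respect to $\fg$ interchanges them.}

\textbf{Proof.} Extend $\delta$ and the $\alpha_i$ by zero on $\ft$. Since
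$\ft$ acts on $U_i$ with trace zero, $\alpha_i$ is the average of the weights
of $(U_i^+)_\C$. Each of these weights is a $\gamma_a$, $a\in I_i$, plus a
nonnegative combination of the $\gamma_b$, $b\in I_\fm$. So (3-1) gives
\[
\delta=\sum_{a\in I}u_a\gamma_a,\qquad u_a\geq0,\qquad
u_a>0\text{ for }a\notin I_\fm .
\]
Each $\gamma_a^\vee$ lies in $(\ft\oplus\fa)_\C$, where $\delta$ vanishes.
Hence $Cu=0$. No block is indexed by a subset of $I_\fm$, for it would give an
ideal of $\fm_\C$ acting trivially on $\fg^1_\C$. By (4-1) every block $D$ is
affine, and by (4-2) we have a homomorphism $\fg'(D)\to\fg_\C$. It is graded
if $e_a$ is given degree $0$ for $a\in I_\fm$ and degree $1$ otherwise.

A nonzero element of the root lattice of $D$ that vanishes on all coroots has
nonzero degree, by (4-1). So a graded ideal of $\fg'(D)$ is also graded by
the root lattice, and is an ideal of $\fg(D)$. By (4-2) it is central or
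equal to $\fg'(D)$. In particular the kernel of our homomorphism is central.
Conversely, the image of $\mathfrak c$ lies in $(\ft\oplus\fa)_\C$ and
commutes with all $e_a$ and $f_a$, so it is zero by Lemma 5 (3). The images of
the different blocks commute and have no center. Their sum is therefore
direct, and they are the minimal graded ideals of $\fg_\C$.

The conjugation with respect to $\fg$ permutes these ideals. Each of its
orbits gives an $\widehat\fa$-stable ideal of $\fg$ that meets $\fg^1$, and
thus contains some $U_i^+$. By (3-3) this ideal contains $h_i$, hence $U_j^+$
for each $j$ adjacent to $i$. As the diagram of $W$ is connected, it contains
$\fg^1$. So there is only one orbit.$\square$

\head{Remark 2.} The diagram of $C$ arises by gluing the Satake diagrams of
the $\fg_J$, with $I_\fm$ as the set of black nodes. So Lemma 6 excludes
marked diagrams directly. Take the type $\widetilde C_2$ with multiplicities
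$(6,9,6)$ or $(9,6,9)$; all its proper subdiagrams belong to symmetric
spaces. Both algebras $\fg_J$ would be $\mathfrak e_{6(-14)}$. They would
share their black subdiagram $A_3$, which belongs to the only simple ideal of
$\fm$ acting nontrivially on the middle $U_i$. A block of $C$ would then
have, respectively, at least seven nodes and a node with four neighbors, or
three branch nodes. No affine diagram does.$\square$

\head{Lemma 7.} \textsl{There are a compact, simply connected, simple group
$G$ with Lie algebra $\fu$, a Hermann subgroup $H$, and identifications}

\textsl{(a) of $\fk$ with a dense subalgebra of the Lie algebra of $P(G,H)$,}

\textsl{(b) of the affine space
$\mathcal A=\{y\in\widehat\fp\mid\delta(y)=1\}$ with a dense subspace of
$L^2([0,1],\fu)$,}

\noindent\textsl{under which the adjoint action of $\fk$ on $\mathcal A$ is
the infinitesimal action of $P(G,H)$. For the resulting $\fk$-invariant inner
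product $(\,,)$ on $\fp$, the space $\fa$ is orthogonal to all $\fp_\alpha$.
Finally, $\fa$ has only finitely many weights in $\fg$.}

\textbf{Proof.} Realize one summand of $\fg_\C$ as $\cL=\cL(\fs,\sigma)$, and
let $\cL_\fu\subset\cL$ consist of the $\fu$-valued loops. On $\cL$ we have
$[d,u]=-\sqrt{-1}\,u'$. The elements of $\fa$ act on $\cL$ as constant loops,
which proves the last assertion.

If there are two summands, projection identifies $\fg$ with the real Lie
algebra $\cL$, and $\theta$ with $\omega$. Thus
$\fk=\sqrt{-1}\,\fp=\cL_\fu$. In this case put $\ell=T$, and let $H$ be the
graph of $\sigma$.

If there is one summand, then $\fg_\C=\cL$ and
$\fk\oplus\sqrt{-1}\,\fp=\cL_\fu$. Extend $\theta$ complex linearly. It
reverses degrees and commutes with $\omega$. Let $q$ be multiplication by
$e^{\sqrt{-1}mt}$ on $\cL$. The operator $\theta q\theta q$ has degree zero
and commutes with $\ad\cL$. Its eigenspaces are graded ideals, so it is a
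scalar $c$. Conjugating the identity $\theta q\theta=cq^{-1}$ by $\omega$,
and using $\omega q\omega=q^{-1}$, we get $|c|=1$. After a translation of the
parameter $t$ we may assume $c=1$. Then $\theta$ preserves $(q-1)\cL$, the
kernel of evaluation at $t=0$. So it induces an automorphism $\rho$ of $\fs$
that preserves $\fu$. Since $\theta$ reverses degrees,
\[
(\theta u)(t)=\rho\,u(-t).
\]
From $\theta^2=1$ and $\theta\cL=\cL$ we get $\rho^2=1$ and
$\rho\sigma^{-1}=\sigma\rho$, whence $(\sigma\rho)^2=1$. Now
\[
\fk=\{u\in\cL_\fu\mid u(-t)=\rho u(t)\},\qquad
\sqrt{-1}\,\fp=\{w\in\cL_\fu\mid w(-t)=-\rho w(t)\},
\]
and every $u\in\fk$ has $u(0)\in\fu^\rho$ and $u(T/2)\in\fu^{\sigma\rho}$. In
this case put $\ell=T/2$ and $H=G^\rho\times G^{\sigma\rho}$. Neither $\rho$
nor $\sigma\rho$ is the identity, since both act as $-1$ on the constant
loops in $\fa$.

In both cases the points of $\mathcal A$ have the form
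$(d-\sqrt{-1}\,w)/\delta(d)$ with $w\in\sqrt{-1}\,\fp$, and
\[
[u,\,d-\sqrt{-1}\,w]=-\sqrt{-1}\,\bigl([u,w]-u'\bigr),\qquad u\in\fk .
\]
Send $u$ to $u(\ell t)$ and $w$ to $\ell\,w(\ell t)$, $0\le t\le1$. The
expression $[u,w]-u'$ then becomes the infinitesimal action of $P(G,H)$.

An $H^1$ path on $[0,\ell]$ whose pair of end points lies in the Lie algebra
of $H$ extends to an $H^1$ loop with the symmetries that define $\fk$. Its
Fourier partial sums lie in $\fk$ and converge in $H^1$. This proves density
in (a), and the same argument in $L^2$ proves it in (b). By these symmetries,
$(\,,)$ is a multiple of the $L^2$ product over $[0,2\pi]$. The loops in
$\fa$ are constant and those in $\fp_\alpha$ have no constant term, so they
are orthogonal.$\square$

\head{Remark 3.} The normal form of $\theta$ and its relation to Hermann
subgroups are known; see Heintze and Gro\ss\ [HG] on involutions of the
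second kind. We gave the argument in order to keep track of the
grading.$\square$

\section{A rigidity property of isoparametric submanifolds of rank at least
$2$}

So far $\fk$ is related to $V$ only through the subalgebras $\fm+\fk_J$,
which lie in both $\fk$ and $\cK$. The next result joins these inclusions.
Its proof is given at the end of the section.

\head{Lemma 8.} \textsl{The algebra $\fk$ is generated by $\fm$ and the
$\fk_{\alpha_i}$. There is a homomorphism $\pi:\fk\to\cK$ that is the
identity on $\fm+\fk_J$ for every edge $J$.}

\head{Lemma 9.} \textsl{If $\eta\in\fk_\alpha$, $h\in\widehat\fa$ and
$\alpha(h)=0$, then $\pi(\eta)h=0$.}

\textbf{Proof.} For $X\in U_i$, (3-3) gives
\begin{equation}
[\kappa_X,h]=-\alpha_i(h)X\quad(h\in\widehat\fa),\qquad
[\kappa_X,X]=|X|^2h_i \tag{5-1}
\end{equation}
in $\widehat\fg$. The same formulas hold for the action of $\kappa_X$ on
$\widehat V$; the second is an identity in $\fg_J$. By the last assertion of
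Lemma 7, each string of weights $\beta+\mathbb Z\alpha_i$ in $\widehat\fg$ is
finite. So $\ad\kappa_X$ is locally finite. Choose $X$ so that the rotation
which $\kappa_X$ generates in the plane of $h_i$ and $X$ is a half turn at
time $1$. Then the automorphism $e^{\ad\kappa_X}$ of $\widehat\fg$ and the
isometry $e^{\kappa_X}\in K$ both act on $\widehat\fa$ as the reflection in
$L_i$. Taking products, we obtain for each $w\in W$ an automorphism $n_w$ of
$\widehat\fg$ commuting with $\theta$, and an element $g_w\in K$. Both induce
$w$ on $\widehat\fa$, and
\begin{equation}
n_w\fk_\alpha=\fk_{w\alpha},\qquad
\pi(n_w\eta)=g_w\,\pi(\eta)\,g_w^{-1}. \tag{5-2}
\end{equation}

Suppose first that $\alpha|_\fa\neq0$. No root vanishes at a point of
$\Omega$, and the set of roots is $W$-invariant. So the hyperplane
$\alpha=0$ of $\Sigma$ meets no open chamber, and must be $wL_i$ for some $w$
and $i$. By (5-2) and (3-5) we may assume that $\alpha$ is $\alpha_i$ or
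$2\alpha_i$. Then $\pi(\eta)$ is a canonical field along $L_i$, and so
vanishes on $L_i$.

Suppose now that $\alpha|_\fa=0$. Then $\alpha$ is a multiple of $\delta$ and
is fixed by $W$. By (2-5) and (5-2), the span $N$ of
$\pi(\fk_\alpha)\widehat\fa$ is a finite dimensional subspace of $T_xM$,
invariant under all $g_w$. Let $\nu_L$ be the squared Hilbert--Schmidt norm
of the orthogonal projection $N\to E_L$. Since $g_wE_L=E_{wL}$,
\[
\nu_{wL}=\nu_L,\qquad\text{while}\qquad\sum_{L\in\cF}\nu_L\le\dim N .
\]
Every $W$-orbit in $\cF$ is infinite. So all $\nu_L$ vanish, and
$N\subset E_0$. By (2-5), $\pi(\eta)$ is constant on $\Sigma$. That is, it
annihilates $\fa=\ker\alpha$.$\square$

\bigskip

For $u\in\fg_\alpha$ we have $[u+\theta u,h]=-\alpha(h)(u-\theta u)$. By
Lemma 9 there is a unique vector $\Phi(u-\theta u)\in T_xM$ with
\[
\pi(u+\theta u)h=-\alpha(h)\,\Phi(u-\theta u)\qquad
\text{for all }h\in\widehat\fa .
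\]
Using this for $\alpha>0$, and the identity on $\widehat\fa$, we get a linear
map $\Phi:\widehat\fp\to\widehat V$. It sends $\fp$ to vectors and
$\mathcal A$ to points, and
\begin{equation}
\Phi[\eta,h]=\pi(\eta)h,\qquad\eta\in\fk,\ h\in\widehat\fa . \tag{5-3}
\end{equation}
In particular $\Phi$ is the identity on $V_J=\fa_J+[\fk_J,\fa_J]$ for each
edge $J$.

\head{Lemma 10.} \textsl{(1) $\Phi[\zeta,y]=\pi(\zeta)\Phi y$ for all
$\zeta\in\fk$ and $y\in\widehat\fp$.}

\textsl{(2) There is a constant $c>0$ with
$\langle\Phi y,\Phi y'\rangle=c\,(y,y')$ for all $y,y'\in\fp$.}

\textbf{Proof.} (1) The elements $\zeta$ for which this holds for all $y$
form a subalgebra. By Lemma 8 we may assume $\zeta\in\fm$ or
$\zeta\in\fk_{\alpha_i}$. Put $\beta=0$ or $\beta=\alpha_i$ accordingly. By
(5-3) we may assume $y\in\fp_\alpha$.

If $\alpha$ is a multiple of $\beta$, then by (3-5) we have $\zeta\in\fk_J$
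and $y\in V_J$ for an edge $J$, and the identity holds because $\Phi$ is the
identity on $V_J$. Otherwise choose $h\in\widehat\fa$ with $\beta(h)=0$ and
$\alpha(h)\neq0$, and write $y=[\eta,h]$ with $\eta\in\fk_\alpha$. Since
$[\zeta,h]=0$ and $\pi(\zeta)h=0$,
\[
\Phi[\zeta,y]=\Phi[[\zeta,\eta],h]=\pi([\zeta,\eta])h
=\pi(\zeta)\pi(\eta)h=\pi(\zeta)\Phi y .
\]

(2) By (5-1) and invariance, $|X|^2(h_i,v)=(X,X)\langle h_i,v\rangle$ for
$X\in U_i$ and $v\in\fa$. So $\langle h_i,\cdot\rangle$ is a positive
multiple of $(h_i,\cdot)$ on $\fa$. By symmetry the factors agree for
adjacent indices. Hence $\langle\,,\rangle=c\,(\,,)$ on $\fa$ for some $c>0$.

By (1), the symmetric form $\langle\Phi y,\Phi y'\rangle-c\,(y,y')$ on $\fp$
is $\fk$-invariant. So its radical $R$ is a $\fk$-submodule. We have
$\fa\subset R$, because $\Phi\fp_\alpha\subset T_xM$ and
$(\fa,\fp_\alpha)=0$. Therefore $R$ contains $\fp_\alpha=[\fk_\alpha,\fa]$
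whenever $\alpha|_\fa\neq0$.

Let $\alpha>0$ vanish on $\fa$. Then $\fg_\alpha$ is spanned by the brackets
$[e,u]$ with $e\in\fg_{\alpha_i}$, $u\in\fg_{\alpha-\alpha_i}$, $i\in S$, and
\[
(1-\theta)[e,u]=[e+\theta e,\,u-\theta u]-(1-\theta)[\theta e,u].
\]
Neither $\alpha-\alpha_i$ nor $\alpha-2\alpha_i$ vanishes on $\fa$. So both
terms on the right lie in $R$. Thus $R=\fp$.$\square$

\head{Proof of the Theorem.} Only part (2) has to be proved. By Lemmas 7 and
10, $\Phi|_{\mathcal A}$ extends to a similarity of $L^2([0,1],\fu)$ onto a
closed affine subspace $V'\subset V$ that contains $x$. By continuity it
carries the Killing field of $u\in\fk$ on $L^2([0,1],\fu)$ to the field
$\pi(u)$, and so it intertwines their flows. The canonical fields along the
walls belong to $\pi(\fk)$. Hence $K$ preserves $V'$, and $M\subset V'$ by
Lemma 2. Since $M$ is full, $V'=V$.

Identify $V$ with $L^2([0,1],\fu)$ by this similarity, and put $P=P(G,H)$.
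Then $K$ acts through elements of $P$. The orbit $Px$ is closed because the
action is proper, so $M=\overline{Kx}\subset Px$.

Conversely, the fields of $\fk$ are tangent to $M$, and $\fk$ is dense in the
Lie algebra of $P$. For fixed $w$, the vector $[u,w]-u'$ depends continuously
on $u\in H^1$. So all Killing fields of $P$ are tangent to the closed
submanifold $M$, and lie in $\cK$. The group $P$ is connected, since $G$ is
simply connected and $H$ is connected. So $P$ preserves $M$, and $M=Px$. The
isotropy group of $x$ consists of products of flows of $\cK$, so it fixes
$\Sigma$ pointwise. The orbit is therefore principal.$\square$

\bigskip

What remains is the construction of $\pi$.

\head{The proof of Lemma 8.} Let $\fn=\bigoplus_{n\geq1}\fg^n$, and filter
$\fk$ by
\[
\fk^{\le n}=\fm+(1+\theta)(\fg^1+\cdots+\fg^n).
\]
For $u\in\fg^p$ and $v\in\fg^q$ with $p,q\geq1$ we have
\[
[u+\theta u,\,v+\theta v]\equiv(1+\theta)[u,v]\mod\fk^{\le p+q-1}.
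\]
So the associated graded algebra $\gr\fk$ is the subalgebra $\fm\oplus\fn$ of
$\fg$. Since $\fg^1$ generates $\fn$, induction shows that $\fk^{\le n}$ is
spanned by $\fm$ and by the brackets of at most $n$ elements
$\kappa_X=X^++X^-$. This proves the first assertion. The same argument in
$\fr_J$, for an edge $J=\{i,j\}$, shows that
$(\fm+\fk_J)\cap\fk^{\le n}$ is spanned by $\fm$ and by such brackets with
all $X\in U_i\cup U_j$.

Let $\fd\subset\fk\oplus\cK$ be the subalgebra generated by the pairs $(z,z)$,
$z\in\fm$, and $(\kappa_X,\kappa_X)$, $X\in U_i$, $i\in S$. It contains the
diagonal copy of each $\fm+\fk_J$. It is enough to show that the projection
$\fd\to\fk$ is bijective, for then $\fd$ is the graph of the required $\pi$.

Let $\fd^{\le n}$ be spanned by the $(z,z)$ and by the brackets of at most
$n$ pairs $(\kappa_X,\kappa_X)$. This is a Lie algebra filtration, because
$[z,\kappa_X]=\kappa_{zX}$ in both factors. The projection induces a
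surjection
\[
\varphi:(\gr\fd)_\C\to(\fm\oplus\fn)_\C ,
\]
which is bijective in degrees $0$ and $1$. Let $\widetilde e_a$, $a\in I$, be
the preimage of $e_a$ in these degrees.

For an edge $J=\{i,j\}$ the diagonal map $\fm+\fk_J\to\fd$ respects the
filtrations, by the first paragraph. It induces a homomorphism
$\fm\oplus(\fn\cap\fr_J)\to\gr\fd$ whose complexification sends $e_a$ to
$\widetilde e_a$. So the $\widetilde e_a$ with $a\in I_\fm\cup I_i\cup I_j$
satisfy the Serre relations. If $i\neq j$ are not adjacent, then
$[\widetilde e_a,\widetilde e_b]=0$ for $a\in I_i$ and $b\in I_j$, by Lemma 3
(1) and Lemma 5 (2). Thus the $\widetilde e_a$ satisfy all Serre relations of
$C$.

By Lemma 6 and (4-2), these relations present the subalgebra of $\fg_\C$
generated by the $e_a$. So $e_a\mapsto\widetilde e_a$ defines a homomorphism,
and $\varphi$ is injective on the subalgebra generated by the
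$\widetilde e_a$. This subalgebra contains the whole part of degree $1$,
which arises from its lowest weight vectors by applying the $\widetilde e_b$,
$b\in I_\fm$. It therefore contains all parts of positive degree. Hence
$\varphi$ is bijective in every degree, and so $\fd\to\fk$ is
bijective.$\square$

\head{Remark 4.} The proof of Lemma 8 shows that the relations of $\fk$ come
from pairs of nodes. For split Kac--Moody algebras a presentation of this
kind is due to Berman [Be]. The principle that the rank two residues govern a
geometry of higher rank comes from Tits' theory of buildings, on which [Th]
is based.$\square$

\begin{center}
\textbf{References}
\end{center}

[Be] S. Berman, On generators and relations for certain involutory
subalgebras of Kac--Moody Lie algebras, Comm. Algebra 17 (1989), 3165--3185.

[Da] J. Dadok, Polar coordinates induced by actions of compact Lie groups,
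Trans. Amer. Math. Soc. 288 (1985), 125--137.

[Du] H. Duan, A problem of Hsiang-Palais-Terng on isoparametric submanifolds,
arXiv preprint, December 2003.

[EH] J.-H. Eschenburg and E. Heintze, Polar representations and symmetric
spaces, J. Reine Angew. Math. 507 (1999), 93--106.

[FKM] D. Ferus, H. Karcher and H. F. M\"unzner, Cliffordalgebren und neue
isoparametrische Hyperfl\"achen, Math. Z. 177 (1981), 479--502.

[GH1] C. Gorodski and E. Heintze, Homogeneous structures and rigidity of
isoparametric submanifolds in Hilbert space, J. Fixed Point Theory Appl. 11
(2012), 93--136; arXiv:1205.2701.

[GH2] C. Gorodski and E. Heintze, The affine root system of an isoparametric
submanifold in Hilbert space, J. Lie Theory 36 (2026), 43--49.

[He] S. Helgason, Differential geometry, Lie groups, and symmetric spaces,
Academic Press, New York, 1978.

[HG] E. Heintze and C. Gro\ss, Finite order automorphisms and real forms of
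affine Kac--Moody algebras in the smooth and algebraic category, Mem. Amer.
Math. Soc. 219 (2012); arXiv:0903.5431.

[HL1] E. Heintze and X. Liu, A splitting theorem for isoparametric
submanifolds in Hilbert space, J. Diff. Geom. 45 (1997), 319--335.

[HL2] E. Heintze and X. Liu, Homogeneity of infinite dimensional
isoparametric submanifolds, Ann. of Math. 149 (1999), 149--181.

[HPT] W. Y. Hsiang, R. Palais and C. L. Terng, The topology of isoparametric
submanifolds, J. Diff. Geom. 27 (1988), 423--460.

[HPTT] E. Heintze, R. Palais, C. L. Terng and G. Thorbergsson, Hyperpolar
actions on symmetric spaces, in: Geometry, topology, and physics for Raoul
Bott, International Press, 1995, 214--245.

[K1] V. G. Kac, Simple irreducible graded Lie algebras of finite growth,
Math. USSR Izv. 2 (1968), 1271--1311.

[K2] V. G. Kac, Infinite dimensional Lie algebras, 3rd ed., Cambridge
University Press, 1990.

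[Ko] B. Kostant, On the existence and irreducibility of certain series of
representations, in: Lie groups and their representations, Halsted, New York,
1975, 231--329.

[Si] J. Simons, On the transitivity of holonomy systems, Ann. of Math. 76
(1962), 213--234.

[T1] C. L. Terng, Proper Fredholm submanifolds of Hilbert space, J. Diff.
Geom. 29 (1989), 9--47.

[T2] C. L. Terng, Polar actions on Hilbert space, J. Geom. Anal. 5 (1995),
129--150.

[Th] G. Thorbergsson, Isoparametric foliations and their buildings, Ann. of
Math. 133 (1991), 429--446.

[TT] C. L. Terng and G. Thorbergsson, Submanifold geometry in symmetric
spaces, J. Diff. Geom. 42 (1995), 665--718.

[We] K. Weinl, Homogeneous isoparametric submanifolds of Hilbert space,
Dissertation, Universit\"at Augsburg, 2006.

\end{document}
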